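\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introconjecture}{Conjecture}
\renewcommand{\theintroconjecture}{\Alph{introconjecture}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
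\DeclareMathOperator{\im}{Im}

\title{Modular equations of two prime orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A formal series $f=q^{-1}+\sum_{n\geq 1}a_nq^n$ satisfies a modular equation of prime order $p$ if the symmetric functions of $f(q^p)$ and the $p$ conjugates of $f(q^{1/p})$ are polynomials in $f$. By a theorem of Cummins and Gannon, a series with algebraic integer coefficients that satisfies modular equations of all orders in a suitable arithmetic progression is either a Hauptmodul or of the form $q^{-1}+cq$. We show that two prime orders already force this conclusion, with no assumption on the coefficients or on convergence. The finiteness conjecture of Cohn and McKay follows. The main step is a rigidity theorem on an arbitrary complex curve: two correspondences which commute, and whose generic orbits are infinite and meet in a single point, are \'etale for a common orbifold structure.
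\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $p$ and $\ell$ are distinct primes, $\HH$ is the upper half-plane, $e(z)=\exp(2\pi i z)$, and $q=e(\tau)$. A \emph{normalized series} is a formal Laurent series $f(\tau)=q^{-1}+\sum_{n\geq 1}a_nq^n$ with complex coefficients. We say that $f$ \emph{satisfies a modular equation of order $p$} if there is a polynomial $F_p\in\CC[X,Y]$ such that
\begin{equation}\label{eqn:modeq}
F_p(f(\tau),Y)=\bigl(Y-f(p\tau)\bigr)\prod_{j=0}^{p-1}\Bigl(Y-f\Bigl(\frac{\tau+j}{p}\Bigr)\Bigr)
\end{equation}
as formal series in $q^{1/p}$. This holds, for instance, whenever $F_p(f(\tau),f(p\tau))=0$ for a symmetric polynomial $F_p$ which is monic of degree $p+1$ in $Y$.

Suppose $\Gamma\subset\PSL_2(\RR)$ is a lattice of genus zero in which the stabilizer of $\infty$ is generated by $\tau\mapsto\tau+1$. Its field of modular functions has a unique generator whose expansion is a normalized series, called the \emph{Hauptmodul} of $\Gamma$. The Hauptmoduls of monstrous moonshine satisfy modular equations of all orders prime to their level, and one would like to know how many such equations are needed to recover the group from the series. One is not enough (Example \ref{ex:one}). Cohn and McKay \cite{CM96} conjectured that two prime orders leave only a bounded number of possibilities for $f$, and they verified this by computer for the orders $2$ and $3$. In the form discussed in \cite[Ch.~7]{Gan06}, the conjecture asserts that $f$ is then a Hauptmodul or a ``modular fiction'' $q^{-1}+cq$.

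\subsection{New results}

We prove three theorems. The first establishes the conjecture for every pair of primes.

\begin{theorem}[Theorems \ref{thm:dichotomy} and \ref{thm:level}]\label{intro:main}
Let $f$ be a normalized series which satisfies modular equations of orders $p$ and $\ell$. Then one of the following holds.
\begin{enumerate}[label=(\alph*),nosep]
\item $f=q^{-1}+cq$, where $c^p=c^\ell=c$.
\item $f$ converges on $\HH$ and is the Hauptmodul of a genus zero group $\Gamma$ commensurable with $\PSL_2(\ZZ)$. There is an integer $N$ prime to $p\ell$ such that $\Gamma$ contains every element of $\Gamma_0(N)$ whose lower right entry lies in the subgroup $\langle -1,p,\ell\rangle$ of $(\ZZ/N\ZZ)^\times$.
\end{enumerate}
\end{theorem}

In particular $\Gamma\supseteq\Gamma_1(N)$ in case (b). One cannot replace $\Gamma_1(N)$ by $\Gamma_0(N)$ in general (Example \ref{ex:five}). The closest earlier result is that of Cummins and Gannon \cite{CG97}, which requires infinitely many modular equations; we review the literature in \S\ref{sec:series}.

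The second theorem is the finiteness statement. For $|\zeta|=1$, call the normalized series $f_\zeta=q^{-1}+\sum_n\zeta^{n+1}a_nq^n$ a \emph{rotation} of $f$.

\begin{theorem}[Corollary \ref{cor:finite}]\label{intro:finite}
For given $p$ and $\ell$, only finitely many normalized series satisfy modular equations of orders $p$ and $\ell$. As $p$ and $\ell$ run over all pairs of distinct primes, the series that occur are finite in number up to rotation, and only finitely many of them have real coefficients.
\end{theorem}

Both results come from the third, in which no series or cusps appear. The terms in it are defined in \S\ref{subsec:general}. Roughly, \emph{unbounded} means that a generic orbit is infinite, and \emph{independent} means that the two orbits of a generic point meet only in that point.

\begin{theorem}[Theorem \ref{thm:uniformization}]\label{intro:rigidity}
Let $S$ and $T$ be unbounded, independent, commuting correspondences on a complex curve $C$. Then the complement of a finite subset of $C$ is a quotient $\Gamma\backslash D$ of a simply connected Riemann surface, in such a way that every component of $S$ and of $T$ is induced by an automorphism of $D$ commensurating $\Gamma$. If $D=\HH$, then $\Gamma$ is arithmetic, so $S$ and $T$ are Hecke correspondences.
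\end{theorem}

Iterating a single correspondence usually produces a tower of covers of $C$ that is branched over infinitely many points. A second correspondence prevents this, because it can be used to slide any given path of the first one away from the branch locus. The tower is then finitely ramified, and its ramification indices define the orbifold $\Gamma\backslash D$.

\subsection{A conjecture on composite orders}

A modular equation of any order $n>1$ is defined by taking the product in \eqref{eqn:modeq} over the maps $\tau\mapsto(a\tau+b)/d$ with $ad=n$, $0\leq b<d$ and $\gcd(a,b,d)=1$. Theorem \ref{intro:main} and Ritt's theorem on commuting rational functions suggest the following.

\begin{introconjecture}
A normalized series which satisfies modular equations of two multiplicatively independent orders is a Hauptmodul or has the form $q^{-1}+cq$.
\end{introconjecture}

We treat only prime orders here. When the two orders have a common factor the associated correspondences are not independent, and Theorem \ref{intro:rigidity} does not apply.

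\subsection{Outline}

In \S\ref{sec:background} we set up the language of correspondences and state the results on arithmetic groups that we use. Theorem \ref{intro:rigidity} is proved in \S\ref{sec:rigidity}. In \S\ref{sec:series} we apply it to modular equations and show that $f$ is a Hauptmodul or a fiction. In \S\ref{sec:level} we show that the group is a congruence group and control its level. Theorem \ref{intro:finite} and two examples are in \S\ref{sec:finite}.

\section{Correspondences and arithmetic groups}\label{sec:background}

\subsection{General notions}\label{subsec:general}

Let $C$ be a smooth connected projective curve over $\CC$, and let $\Omega$ be an algebraic closure of its function field. A point $a\in C(\Omega)$ is \emph{generic} if it does not lie in $C(\CC)$. Such a point is a $\CC$-embedding $\CC(C)\to\Omega$, whose image we denote by $K_a$. Since $\Omega$ is an algebraic closure of each $K_a$, the group $\Aut(\Omega/\CC)$ is transitive on generic points.

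By a \emph{correspondence} on $C$ we mean a reduced curve $S\subset C\times C$ which is stable under exchanging the factors, and each of whose irreducible components dominates both factors. If $(a,b)\in S$ we write $a\sim_S b$ and call $b$ an \emph{$S$-neighbor} of $a$. Each point has finitely many neighbors, and the neighbors of a generic point are generic. An \emph{$S$-path} is a finite sequence of successive neighbors. The \emph{orbit} $O_S(a)$ is the set of points joined to $a$ by an $S$-path. For correspondences $S$ and $T$, we say that
\begin{enumerate}[label=(\alph*),nosep]
\item $S$ is \emph{unbounded} if $O_S(a)$ is infinite for generic $a$;
\item $S$ and $T$ \emph{commute} if, whenever $a$ is generic and $a\sim_S b\sim_T c$, there is a point $b'$ with $a\sim_T b'\sim_S c$;
\item $S$ and $T$ are \emph{independent} if $O_S(a)\cap O_T(a)=\{a\}$ for generic $a$.
\end{enumerate}
Each condition may be checked at a single generic point $a$. Reversing paths shows that (b) is symmetric in $S$ and $T$. The \emph{joint orbit} of $a$ is the set of points reached from $a$ by steps of both kinds.

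\begin{lemma}\label{lem:grid}
Suppose $S$ and $T$ commute, and let $V$ be the joint orbit of a generic point.
\begin{enumerate}[label=(\alph*),nosep]
\item If $a_0,\dots,a_n$ is an $S$-path in $V$ and $c_0\in O_T(a_0)$, then there is an $S$-path $c_0,\dots,c_n$ with $c_i\in O_T(a_i)$ for all $i$.
\item If $S$ and $T$ are independent, then $O_S(a)\cap O_T(b)$ is a single point for all $a,b\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), induction reduces us to the case where $n=1$ and $c_0\sim_T a_0$. Then $a_1\sim_S a_0\sim_T c_0$, so there is a point $c_1$ with $a_1\sim_T c_1\sim_S c_0$. For (b), a path from $a$ to $b$ can be rearranged so that all its $S$-steps come first. Hence the two orbits share a point $c$, and their intersection is $O_S(c)\cap O_T(c)=\{c\}$.
\end{proof}

\subsection{Reduction}

A \emph{place} $w$ of $\Omega$ is a nontrivial valuation which is trivial on $\CC$. Its residue field is $\CC$, and it gives a reduction map $C(\Omega)\to C(\CC)$, written $a\mapsto\bar a$, which takes neighbors to neighbors. Let $\Sigma_S\subset C(\CC)$ be the finite set of points above which the first projection $S\to C$ is not \'etale. By symmetry, the second projection is also \'etale outside $\Sigma_S$.

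\begin{lemma}\label{lem:hensel}
Suppose $a$ is generic and $\bar a\notin\Sigma_S$. Then reduction is a bijection from the $S$-neighbors of $a$ to the $S$-neighbors of $\bar a$. An element of $\Aut(\Omega/\CC)$ which preserves $w$ and fixes $a$ fixes every $S$-neighbor of $a$.
\end{lemma}

\begin{proof}
The pullback of $S\to C$ along $a$ is finite \'etale over the valuation ring of $w$. That ring is strictly henselian, so the pullback is a disjoint union of sections. This gives the bijection. An automorphism as in the statement permutes the neighbors of $a$, and it does not change their reductions because it acts trivially on the residue field $\CC$.
\end{proof}

\subsection{Finite orbits}

The next lemma is a special case of known results; see \cite{Bel23}. We include the short proof, which follows Jouanolou's argument with logarithmic forms \cite{Jou78}.

\begin{lemma}\label{lem:finite-orbits}
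If $S$ is unbounded, then $C(\CC)$ contains only finitely many finite $S$-orbits.
\end{lemma}

\begin{proof}
Otherwise there are infinitely many finite orbits $A_1,A_2,\dots$ disjoint from $\Sigma_S$. Let $\tilde S$ be the normalization of $S$, with projections $\pi_1,\pi_2$. We have $\pi_1^{-1}(A_i)=\pi_2^{-1}(A_i)$, and both projections are unramified on this set. Consider the rational $1$-forms $\omega$ on $C$ whose poles are simple and lie in $\bigcup_iA_i$, and whose residue is constant on each $A_i$. They form a vector space of infinite dimension. For each of them, $\pi_1^*\omega-\pi_2^*\omega$ has no poles, so it lies in the finite-dimensional space $H^0(\tilde S,\Omega^1)$. Hence there are two linearly independent forms with $\pi_1^*\omega=\pi_2^*\omega$. Their ratio is a nonconstant function $h$ with $h\circ\pi_1=h\circ\pi_2$. Every orbit then lies in a fiber of $h$, so $S$ is not unbounded.
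\end{proof}

\subsection{Arithmetic groups}

We identify $\PSL_2(\RR)$ with $\PGL_2^+(\RR)$, and we do not distinguish between a group of matrices and its image there. We use three published results.

\begin{theorem}[{Margulis \cite[Ch.~IX]{Mar91}}]\label{thm:margulis}
A lattice in $\PSL_2(\RR)$ which has infinite index in its commensurator is arithmetic.
\end{theorem}

Recall also that an arithmetic lattice with a cusp is conjugate to a group commensurable with $\PSL_2(\ZZ)$. Any group commensurable with $\PSL_2(\ZZ)$ has $\PP^1(\QQ)$ as its set of cusps and $\PGL_2^+(\QQ)$ as its commensurator \cite[Ch.~8]{MR03}.

\begin{theorem}\label{thm:csp}
Let $R=\ZZ[1/p]$ and $M\geq 1$. The subgroup of $\SL_2(R)$ generated by the matrices $\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\Mr&1\end{smallmatrix}\right)$, for $r\in R$, contains the kernel of $\SL_2(R)\to\SL_2(\ZZ/N\ZZ)$ for some $N$ prime to $p$.
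\end{theorem}

Indeed, this subgroup has finite index by Vaserstein and Liehl \cite{Vas72,Lie81}, and every subgroup of finite index is a congruence subgroup by Mennicke and Serre \cite{Men67,Ser70}.

\begin{theorem}[{Thompson \cite{Tho80}}]\label{thm:thompson}
The lattices of genus zero in $\PSL_2(\RR)$ which contain some principal congruence subgroup $\Gamma(N)$ fall into finitely many conjugacy classes.
\end{theorem}

\section{New rigidity results}\label{sec:rigidity}

Several conditions are known to force a correspondence to come from a group.
\begin{itemize}[label={$\cdot$}]
\item Commuting rational functions of degree at least $2$ with no common iterate are quotients of affine maps \cite{Rit23}. Eremenko \cite{Ere90} proved this by constructing an invariant orbifold.
\item An unbounded \'etale correspondence on a hyperbolic curve is a Hecke correspondence, by Theorem \ref{thm:margulis}; see \cite{Moc98}.
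\item Clozel and Ullmo \cite{CU03} characterize the Hecke correspondences on a modular curve by the invariance of the hyperbolic measure, and use this to study their commutants.
\end{itemize}
In our situation neither correspondence is assumed to be a map, to be \'etale, or to preserve a measure. We construct the orbifold from the field generated by a generic orbit. For a single correspondence, this field is studied in \cite{Kri18}.

For the rest of this section, $S$ and $T$ are unbounded, independent, commuting correspondences on $C$. Fix a generic point $\xi$, let $V$ be its joint orbit, and put $K=K_\xi$. Let $L$ be the compositum of the fields $K_a$ for $a\in V$. Any automorphism of $\Omega/\CC$ which sends one point of $V$ to another preserves $V$, and hence $L$. In particular, $L/K_a$ is Galois for every $a\in V$.

\begin{theorem}\label{thm:ramification}
The extension $L/K$ is ramified above only finitely many points of $C$.
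\end{theorem}

\begin{proof}
Put $\Sigma=\Sigma_S\cup\Sigma_T$. Call a point $x\in C(\CC)\smallsetminus\Sigma$ \emph{$T$-free} if infinitely many points can be reached from $x$ by $T$-paths avoiding $\Sigma$. If $x\notin\Sigma$ is not $T$-free, then the finite set of points so reached is either a whole $T$-orbit or contains a $T$-neighbor of a point of $\Sigma$. Two such sets are equal or disjoint. There are finitely many of the first kind by Lemma \ref{lem:finite-orbits}, and clearly finitely many of the second. So all but finitely many points are $T$-free, and likewise all but finitely many are $S$-free.

Let $x$ be both $S$-free and $T$-free. Let $w$ be a place with $\bar\xi=x$, and let $\sigma\in\Gal(\Omega/K)$ preserve $w$. We must show that $\sigma$ fixes every point of $V$.

Consider an $S$-path $\xi=a_0,\dots,a_n$. Only finitely many points of $C(\CC)$ are joined to $\Sigma$ by an $S$-path of length at most $n$. Since $x$ is $T$-free, there is a $T$-path $x=x_0,\dots,x_k$ which avoids $\Sigma$ and whose endpoint $x_k$ is not one of them. By Lemma \ref{lem:hensel}, it lifts to a $T$-path $\xi=b_0,\dots,b_k$ with $\bar b_i=x_i$, and $\sigma$ fixes each $b_i$. By Lemma \ref{lem:grid}(a), there is an $S$-path
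\[
b_k=c_0,\ c_1,\ \dots,\ c_n\qquad\text{with } c_n\in O_T(a_n).
\]
Its reduction is an $S$-path of length $n$ starting at $x_k$, and therefore avoids $\Sigma$. By Lemma \ref{lem:hensel} again, $\sigma$ fixes each $c_i$. Thus $\sigma$ preserves both $O_S(\xi)$ and $O_T(c_n)$. By Lemma \ref{lem:grid}(b), the only common point of these orbits is $a_n$. Hence $\sigma$ fixes $a_n$.

This shows that $\sigma$ fixes $O_S(\xi)$ pointwise. Since $x$ is also $S$-free, $\sigma$ fixes $O_T(\xi)$ pointwise as well. By Lemma \ref{lem:grid}(b), each $v\in V$ is the only point of $O_T(a)\cap O_S(b)$ for some $a\in O_S(\xi)$ and $b\in O_T(\xi)$. So $\sigma$ fixes $v$.
\end{proof}

Let $m(x)\in\{1,2,\dots,\infty\}$ be the ramification index of $L/K$ above $x\in C(\CC)$. Put
\[
E=\{x: m(x)=\infty\},\qquad U=C(\CC)\smallsetminus E.
\]
By Theorem \ref{thm:ramification}, $m(x)=1$ for all but finitely many $x$, and $E$ is finite. For $a\in V$, some automorphism of $L$ takes $\xi$ to $a$. Therefore, for every place $w$,
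\begin{equation}\label{eqn:index}
\text{the ramification index of $w$ in $L/K_a$ is $m(\bar a)$.}
\end{equation}
In particular $\bar a\in U$ if and only if $w$ is discrete on $L$, a condition which does not depend on $a$.

\begin{theorem}\label{thm:uniformization}
There are a simply connected Riemann surface $D$, a properly discontinuous group $\Gamma\subset\Aut(D)$, and a quotient map $u\colon D\to\Gamma\backslash D=U$ with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The field $L$ embeds in the field of meromorphic functions on $D$, so that $\xi$ becomes the map $u$ and each $a\in V$ becomes $u\circ g_a$ for some $g_a\in\Aut(D)$ commensurating $\Gamma$.
\item Each irreducible component of $S$ or $T$ is the closure of $\{(u(z),u(g_az)):z\in D\}$ for some $a\in V$.
\item If $E\neq\varnothing$, then $\Gamma$ is infinite.
\item If $D=\HH$, then $\Gamma$ is an arithmetic lattice.
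\end{enumerate}
\end{theorem}

\begin{proof}
Only finitely many $x\in U$ have $m(x)>1$. So there is a finite Galois subextension $K'/K$ of $L$ with ramification index $m(x)$ above every $x\in U$. Let $U'$ be the preimage of $U$ in the curve with function field $K'$, and let $D$ be the universal cover of $U'$. The composite $u\colon D\to U'\to U$ is the quotient by a properly discontinuous group $\Gamma$, which contains $\pi_1(U')$ with finite index.

For each finite extension $K''/K'$ inside $L$, the preimage $U''$ of $U$ is an unramified cover of $U'$. Choosing compatible covering maps $D\to U''$, we embed $L$ in the field of meromorphic functions on $D$. If $\Gamma$ is finite, this forces $L/K$ to be finite, and then $E=\varnothing$. This proves (c).

Let $a\in V$ and choose $K''\supseteq K_a$. By \eqref{eqn:index} and the sentence following it, $a$ defines a finite map $U''\to U$. As $L/K''$ is unramified over $U''$, this map has local degree $m(x)$ at every point above $x$. Hence the composite $u_a\colon D\to U''\to U$, like $u$, is a branched covering with local degree $m(x)$ at every point above $x$. A germ of $u^{-1}\circ u_a$, or of its inverse, therefore continues holomorphically along every path in $D$. Since $D$ is simply connected, $u_a=u\circ g_a$ for some $g_a\in\Aut(D)$. The group $\pi_1(U'')$ has finite index in both $\Gamma$ and $g_a^{-1}\Gamma g_a$. This proves (a). Each component of $S$ or $T$ has a generic point $(\xi,a)$ with $a\in V$, which gives (b).

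If $D=\HH$, then $U'$ is a hyperbolic surface of finite type, so $\Gamma$ is a lattice. The cosets $\Gamma g_a$ are distinct for distinct $a\in V$, and $V$ is infinite. Now (d) follows from Theorem \ref{thm:margulis}.
\end{proof}

\begin{remark}
The independence hypothesis cannot be dropped, since every correspondence commutes with itself.
\end{remark}

\section{Series with two modular equations}\label{sec:series}

We summarize what was known about normalized series satisfying modular equations.
\begin{itemize}[label={$\cdot$}]
\item The solutions of a single equation of prime order were studied by Mahler \cite{Mah76}.
\item The solutions for the two orders $2$ and $3$ were computed by Cohn and McKay \cite{CM96}.
\item A series which satisfies equations of infinitely many prime orders converges on $\HH$ \cite{Koz99}.
\item A series with algebraic integer coefficients which satisfies equations of all orders $n\equiv 1$ modulo a fixed integer is a Hauptmodul or a fiction \cite{CG97}. See \cite{Car10} for the extension used in generalized moonshine.
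\end{itemize}
Our argument does not begin by proving convergence. We work with formal series until the orbifold has been found.

Let $B$ be the group of maps $\tau\mapsto\alpha\tau+\beta$ with $\alpha,\beta\in\QQ$ and $\alpha>0$. It acts on the right on the algebraically closed field $\bigcup_n\CC((q^{1/n}))$ by $q^r\mapsto e(r\beta)q^{r\alpha}$. We write this action as composition. If $f$ is a normalized series, then $f(\alpha\tau+\beta)$ has leading term $e(-\beta)q^{-\alpha}$. Hence
\begin{equation}\label{eqn:distinct}
f(\alpha\tau+\beta)=f(\alpha'\tau+\beta')\iff\alpha=\alpha'\ \text{ and }\ \beta-\beta'\in\ZZ.
\end{equation}
Let $B_p\subset B$ be the subgroup where $\alpha\in p^{\ZZ}$ and $\beta\in\ZZ[1/p]$. Let $\Delta_p\subset B_p$ consist of the $p+1$ maps $p\tau$ and $(\tau+j)/p$ with $0\leq j<p$. Applying $b\in B$ to \eqref{eqn:modeq} gives
\begin{equation}\label{eqn:neighbors}
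F_p(f\circ b,Y)=\prod_{\delta\in\Delta_p}(Y-f\circ\delta b).
\end{equation}

\begin{proposition}\label{prop:hypotheses}
Suppose $f$ satisfies modular equations of orders $p$ and $\ell$. Let $S$ and $T$ be the closures in $\PP^1\times\PP^1$ of the curves $F_p=0$ and $F_\ell=0$. Then $S$ and $T$ are unbounded, independent, commuting correspondences on $\PP^1$, and $\infty\in E$.
\end{proposition}

\begin{proof}
Take for $\Omega$ the algebraic closure of $\CC(f)$ in $\bigcup_n\CC((q^{1/n}))$, and take $\xi=f$. The polynomial $F_p$ is monic in $Y$, and the roots of $F_p(f,Y)$ are distinct and nonconstant. So $S$ is reduced and its components dominate both factors. Each component has a generic point $(f,f\circ\delta)$ with $\delta\in\Delta_p$. There is $\delta'\in\Delta_p$ such that $\delta'\delta$ is an integer translation: take $\delta'=\tau/p$ if $\delta=p\tau$, and $\delta'=p\tau$ otherwise. By \eqref{eqn:neighbors}, $(f\circ\delta,f)\in S$. Thus $S$ is a correspondence, and so is $T$.

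The orbit $O_S(f)$ contains the distinct series $f(p^k\tau)$ for $k\in\ZZ$, so $S$ is unbounded, as is $T$. By \eqref{eqn:neighbors} we have $O_S(f)\subseteq f\circ B_p$ and $O_T(f)\subseteq f\circ B_\ell$. These two sets meet only in $f$, by \eqref{eqn:distinct}, so $S$ and $T$ are independent. One step of each kind from $f$, taken in either order, leads exactly to the series $f((a\tau+b)/d)$ with $ad=p\ell$ and $0\leq b<d$. So $S$ and $T$ commute. Finally, the $q$-adic valuation lies above $\infty$ and is not discrete on $L$, which contains every $f(\tau/p^k)$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Suppose $f$ satisfies modular equations of orders $p$ and $\ell$. Then either $f=q^{-1}+cq$ with $c^p=c^\ell=c$, or $f$ converges on $\HH$ and is the Hauptmodul of an arithmetic lattice $\Gamma$ which is commensurated by $\tau\mapsto p\tau$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:uniformization} to the correspondences of Proposition \ref{prop:hypotheses}. Since $\infty\in E$, the quotient $U$ is not compact and $\Gamma$ is infinite. In particular $D\neq\PP^1$.

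Suppose $D=\CC$. The translations in $\Gamma$ form a group of rank one, because rank zero would make $\Gamma$ finite and rank two would make $U$ compact. After an affine change of variable, $\Gamma$ is generated by $z\mapsto z+1$ and possibly $z\mapsto -z$. Replacing $z$ by $-z$ if necessary, we get
\begin{equation}\label{eqn:flat}
u(z)=Ae(-z)+A_0+A_1e(z),\qquad A\neq 0.
\end{equation}
Suppose instead that $D=\HH$. The puncture $\infty$ of $U$ corresponds to a cusp of $\Gamma$. After conjugation, this cusp is $\infty$ and its stabilizer is generated by $z\mapsto z+1$.

In both cases $u(z)=h(e(z))$ for $\im z$ large, where $h(q)=Aq^{-1}+\cdots$ is a convergent Laurent series and $A\neq 0$. Moreover, if $H=\{\im z>y\}$ with $y$ large, then $u(H)$ is a punctured neighborhood of $\infty$, and the connected components of $u^{-1}(u(H))$ are the $\Gamma$-translates of $H$.

We now compare $h$ with $f$, which we regard as a series in $q$. Since $\CC((q))=\CC((1/f))$, there is a series $\phi(X)=X^p+\cdots$ in $\CC((1/X))$ with
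\begin{equation}\label{eqn:phi-f}
\phi(f(q))=f(q^p).
\end{equation}
It satisfies $F_p(X,\phi(X))=0$, so it is algebraic and converges near $\infty$. By Theorem \ref{thm:uniformization}(a), every root of $F_p(u(z),Y)$ has the form $u(gz)$ with $g$ commensurating $\Gamma$. Hence $\phi(u(z))=u(gz)$ for one such $g$, on some half-plane $H'=\{\im z>y'\}$. If $y'$ is large, then $u(gH')\subseteq u(H)$. Multiplying $g$ on the left by an element of $\Gamma$, we may assume $gH'\subseteq H$. This forces $gz=\alpha z+\beta$ with $\alpha>0$, and with $\beta$ real if $D=\HH$. Comparing leading terms as $\im z\to\infty$, we find
\[
\alpha=p,\qquad e(-\beta)=A^{p-1}.
\]
If $D=\HH$, it follows that $|A|=1$. So in both cases we can translate $z$, by an automorphism of $D$, to arrange that $A=1$. With this normalization the same computation gives $\beta\in\ZZ$. Therefore $z\mapsto pz$ commensurates $\Gamma$, and
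\begin{equation}\label{eqn:phi-h}
\phi(h(q))=h(q^p).
\end{equation}

Write $f=h\circ\theta$ with $\theta\in q+q^2\CC[[q]]$. By \eqref{eqn:phi-f} and \eqref{eqn:phi-h}, we have $h(\theta(q^p))=h(\theta(q)^p)$, and so $\theta(q^p)=\theta(q)^p$. Suppose $\theta=q(1+tq^k+\cdots)$ with $k\geq 1$ and $t\neq 0$. Then the coefficient of $q^{p+k}$ is $0$ on the left and $pt$ on the right, which is absurd. Hence $\theta=q$ and $f=h$.

If $D=\HH$, then $f$ is the expansion of the holomorphic function $u\colon\HH\to\CC$, which identifies $\Gamma\backslash\HH$ with $\PP^1\smallsetminus E$. So $f$ is the Hauptmodul of $\Gamma$, and $\Gamma$ is arithmetic by Theorem \ref{thm:uniformization}(d).

If $D=\CC$, then \eqref{eqn:flat} gives $f=q^{-1}+cq$. The sum of the roots in \eqref{eqn:modeq} is then $q^{-p}+cq^p$, and it must be a polynomial in $f$. For $c\neq 0$, it is therefore invariant under $q\mapsto(cq)^{-1}$, which means that $c^p=c$. In the same way $c^\ell=c$.
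\end{proof}

\begin{remark}\label{rmk:fictions}
Every series $f=q^{-1}+cq$ with $c^p=c$ does satisfy a modular equation of order $p$. For $c=0$, take $F_p=(Y-X^p)(Y^p-X)$. For $c\neq 0$, the substitution $q^{1/p}\mapsto(cq^{1/p})^{-1}$ extends $q\mapsto(cq)^{-1}$ and permutes the roots in \eqref{eqn:modeq}. Their symmetric functions are thus invariant Laurent polynomials in $q$, that is, polynomials in $f$.
\end{remark}

\section{The level of the Hauptmodul}\label{sec:level}

In this section $f$ is the Hauptmodul of a lattice $\Gamma$ as in Theorem \ref{thm:dichotomy}, so $\Gamma=\{g\in\PSL_2(\RR):f\circ g=f\}$. We pass from a Hecke operator to the congruence property by way of $\SL_2(\ZZ[1/p])$. This device is due to Serre; see \cite{Tho89}.

\begin{lemma}\label{lem:rational}
The group $\Gamma$ is commensurable with $\PSL_2(\ZZ)$. In particular, $\Gamma\subset\PGL_2^+(\QQ)$.
\end{lemma}

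\begin{proof}
Some conjugate $g\Gamma g^{-1}$ is commensurable with $\PSL_2(\ZZ)$. The point $g\infty$ is one of its cusps, so after multiplying $g$ by an element of $\PSL_2(\ZZ)$ we may assume $g\tau=s\tau+t$. The maps $\tau+1$ and $p\tau$ commensurate $\Gamma$. Their conjugates $\tau+s$ and $p\tau+(1-p)t$ must therefore lie in $\PGL_2^+(\QQ)$. So $s$ and $t$ are rational, and $g$ itself commensurates $\PSL_2(\ZZ)$.
\end{proof}

Let $\Lambda_p\subset\PGL_2^+(\QQ)$ be the group generated by $\Gamma$ and $B_p$.

\begin{lemma}\label{lem:tree}
Inside $\PGL_2(\QQ_p)$, we have $\Gamma=\Lambda_p\cap\PGL_2(\ZZ_p)$.
\end{lemma}

\begin{proof}
Make the nonconstant meromorphic functions on $\HH$ into a graph by joining $a$ to $a'$ when $F_p(a,a')=0$. The group $\PSL_2(\RR)$ acts on this graph by composition. Put $\mathcal V=f\circ B_p$. By \eqref{eqn:neighbors}, the neighbors of $f\circ b$ are the functions $f\circ\delta b$ with $\delta\in\Delta_p$.

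Put $G_0=\PGL_2(\ZZ_p)$. The Bruhat--Tits tree has vertex set $G_0\backslash\PGL_2(\QQ_p)$, and the neighbors of $G_0b$ are the cosets $G_0\delta b$ with $\delta\in\Delta_p$. The group $B_p$ is transitive on its vertices, and $B_p\cap G_0$ is the group of integer translations. By \eqref{eqn:distinct}, the rule $f\circ b\leftrightarrow G_0b$ therefore identifies $\mathcal V$ with this tree. In particular, $\mathcal V$ is the connected component of $f$. It is thus stable under $\Gamma$, and hence under $\Lambda_p$. It follows that $\Lambda_p=\Gamma B_p$.

We now have two right actions of $\Lambda_p$ on the tree $\mathcal V$. The first is $v\mapsto v\circ\lambda$, and the second, written $v\mapsto v\cdot\lambda$, comes from $\PGL_2(\QQ_p)$. They agree on $B_p$. The stabilizer of $f$ is $\Gamma$ for the first action and $\Lambda_p\cap G_0$ for the second. So it is enough to prove that the actions coincide.

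By Lemma \ref{lem:rational} the orbit $f\cdot\Gamma$ is finite, so it lies within some distance $R$ of $f$. Let $\lambda\in\Lambda_p$ and $v=f\circ b$ with $b\in B_p$. Write $b\lambda=\gamma b'$ with $\gamma\in\Gamma$ and $b'\in B_p$. Then
\[
v\circ\lambda=f\cdot b',\qquad v\cdot\lambda=(f\cdot\gamma)\cdot b',
\]
and these vertices are at distance at most $R$. Hence the automorphism $v\mapsto(v\circ\lambda)\cdot\lambda^{-1}$ moves every vertex by at most $R$, and so it fixes every end of the tree. Each vertex has valence $p+1\geq 3$, and is therefore the median of three ends. So the automorphism is the identity.
\end{proof}

\begin{theorem}\label{thm:level}
There is an integer $N$ prime to $p\ell$ such that $\Gamma$ contains every element of $\Gamma_0(N)$ whose lower right entry lies in $\langle -1,p,\ell\rangle\subseteq(\ZZ/N\ZZ)^\times$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:rational}, $\Gamma$ contains $\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$ for some $M\geq 1$. Conjugating by powers of $\tau\mapsto p\tau$, we see that $\Lambda_p$ contains all the generators in Theorem \ref{thm:csp}. So $\Lambda_p$ contains the principal congruence subgroup of $\SL_2(\ZZ[1/p])$ of some level $N_p$ prime to $p$. Lemma \ref{lem:tree} then gives $\Gamma(N_p)\subseteq\Gamma$. The same argument with $\ell$ in place of $p$ gives $\Gamma(N_\ell)\subseteq\Gamma$, with $N_\ell$ prime to $\ell$. Put $N=\gcd(N_p,N_\ell)$, which is prime to $p\ell$. Then $\Gamma$ contains $\Gamma(N_p)\Gamma(N_\ell)=\Gamma(N)$. It also contains $\tau\mapsto\tau+1$, so it contains $\Gamma_1(N)$.

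Let $g\in\Gamma_0(N)$ have lower right entry congruent to $p$. The matrix $g'=g\diag(p,p^{-1})\in\SL_2(\ZZ[1/p])$ is upper triangular and unipotent modulo $N$. Choose $g''\in\SL_2(\ZZ)$ congruent to $g'$ modulo $N_p$. Then $g''\in\Gamma_1(N)\subseteq\Lambda_p$ and $g'(g'')^{-1}\in\Lambda_p$. As $\diag(p,p^{-1})$ lies in $B_p$, we conclude that $g\in\Lambda_p$. By Lemma \ref{lem:tree}, $g\in\Gamma$. The same holds with $\ell$ in place of $p$, and the matrix $-1$ acts trivially. Since $\Gamma_0(N)/\Gamma_1(N)\cong(\ZZ/N\ZZ)^\times$, the theorem follows.
\end{proof}

This completes the proof of Theorem \ref{intro:main}.

\section{Finiteness and examples}\label{sec:finite}

Let $\mathcal M(p,\ell)$ be the set of normalized series which satisfy modular equations of orders $p$ and $\ell$. Let $\mathcal M$ be the union of these sets over all pairs of distinct primes.

\begin{corollary}\label{cor:finite}
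\leavevmode
\begin{enumerate}[label=(\alph*),nosep]
\item The set $\mathcal M$ is finite up to rotation.
\item Only finitely many elements of $\mathcal M$ have real coefficients.
\item Each set $\mathcal M(p,\ell)$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
The fictions in $\mathcal M$ are $q^{-1}$ and rotations of $q^{-1}+q$. By Theorems \ref{thm:level} and \ref{thm:thompson}, the remaining elements are Hauptmoduls of groups in finitely many conjugacy classes. Each group has finitely many classes of cusps. Once a cusp has been moved to $\infty$ and given width $1$, the group is determined up to conjugation by a real translation $\tau\mapsto\tau+t$. This conjugation replaces the Hauptmodul $f$ by $e(t)f(\tau+t)=f_{e(t)}$. This proves (a).

For the other parts, it suffices to bound the admissible rotations of a fixed normalized series $f\neq q^{-1}$. Choose $k$ with $a_k\neq 0$. If $f_\zeta$ has real coefficients, then $\zeta^{k+1}a_k$ is real. This leaves finitely many $\zeta$ and proves (b).

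Let $q^{-p}+\sum_{n\geq 1}b_nq^n$ be the unique polynomial in $f$ of this shape. The corresponding polynomial in $f_\zeta$ is $q^{-p}+\sum_{n\geq 1}\zeta^{p+n}b_nq^n$. If $f_\zeta$ satisfies a modular equation of order $p$, then this series equals the sum of the roots in \eqref{eqn:modeq} for $f_\zeta$. Comparing coefficients of $q^{pk}$ gives
\[
\zeta^{p+pk}\,b_{pk}=\zeta^{k+1}a_k+p\,\zeta^{p^2k+1}a_{p^2k}.
\]
The exponent $k+1$ is smaller than the other two, so this is a nontrivial polynomial equation in $\zeta$. This proves (c).
\end{proof}

Rotations cannot be omitted from (a). By Remark \ref{rmk:fictions}, the set $\mathcal M(p,\ell)$ contains $1+\gcd(p-1,\ell-1)$ fictions. We close with two examples which show that the hypothesis and the conclusion of Theorem \ref{intro:main} are of the right strength.

\begin{example}\label{ex:one}
Let $P$ be a monic polynomial of degree $p$ with no term of degree $p-1$. There is a unique normalized series $f$ with $P(f(\tau))=f(p\tau)$, namely the inverse of the B\"ottcher coordinate of $P$. It satisfies \eqref{eqn:modeq} with $F_p=(Y-P(X))(P(Y)-X)$. Since $f$ determines $P$, a single prime order admits a $(p-1)$-parameter family of solutions.
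\end{example}

\begin{example}\label{ex:five}
Let $f$ be the Hauptmodul of $\Gamma=\pm\Gamma_1(5)$, and let $p\equiv\pm1\pmod 5$. Then $\Gamma\Delta_p$ is a double coset of $\Gamma$ \cite[\S5.2]{DS05}. So the symmetric functions of the $f\circ\delta$ are modular functions for $\Gamma$, holomorphic on $\HH$. A cusp $a/c$ in lowest terms is equivalent to $\infty$ exactly when $(a,c)\equiv\pm(1,0)\pmod 5$. Its image under $\delta\in\Delta_p$ is represented by $(pa,c)$ or $(a+jc,pc)$, divided by $1$ or $p$. This image is equivalent to $\infty$ only if $a/c$ is. The symmetric functions therefore have poles only at the cusp $\infty$, so they are polynomials in $f$. Thus $f\in\mathcal M(11,19)$. However, $\Gamma$ contains no group $\Gamma_0(N)$, because $\Gamma_0(5N)$ has elements with lower right entry congruent to $2$ modulo $5$.
\end{example}

\end{document}
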